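\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title[Divergence of Fourier series on free groups]{Fourier series on free groups diverge in $L_p$ for every $p\neq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_n$ be the map that truncates a Fourier series on a non-abelian free group to the words of length at most $n$. Bo\.zejko and Fendler showed that the $S_n$ are not uniformly bounded on the non-commutative $L_p$ space of the group when $p<3/2$ or $p>3$. We settle the remaining range: they are uniformly bounded only when $p=2$. The norm of $S_n$ is in fact at least a constant times $n^{|1/2-1/p|/256}$, so that Ces\`aro means of small positive order also diverge.

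The same holds for every non-elementary hyperbolic group and every word length. The proof is based on an expansion of the fourth moment of a long product into one term for each cut, and on a polynomial in one letter for which these terms depend in a prescribed way on a phase parameter.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\Gamma$ be a discrete group with a word length $|\cdot|$, let $\lambda$ be its left regular representation, and let $\tau$ be the canonical trace on the von Neumann algebra generated by $\lambda(\Gamma)$. We write $L_p(\widehat\Gamma)$ for the associated non-commutative $L_p$ space, with norm $\|f\|_p=\tau(|f|^p)^{1/p}$. An element $f$ of this space has Fourier coefficients $\hat f(g)=\tau(\lambda(g)^*f)$, and we put
\[
S_nf=\sum_{|g|\le n}\hat f(g)\lambda(g),\qquad P_nf=\sum_{|g|=n}\hat f(g)\lambda(g).
\]
The question is for which $p$ the partial sums $S_nf$ converge to $f$ for all $f\in L_p(\widehat\Gamma)$. Equivalently, for which $p$ are the norms $\|S_n\|_{p\to p}$ bounded?

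For $\Gamma=\Z$ the answer is $1<p<\infty$, by the theorem of M.~Riesz. For $\Z^2$ with Euclidean balls in place of word balls it is $p=2$, by Fefferman's theorem \cite{Fef}. Harmonic analysis on free groups with respect to the length goes back to Haagerup \cite{Haa}, and the following is known about partial sums.

\begin{thm}[Bo\.zejko and Fendler \cite{BF}]\label{thm=BF}
If $\Gamma$ is a non-abelian free group and $1\le p<3/2$ or $3<p<\infty$, then there is $f\in L_p(\widehat\Gamma)$ such that $S_nf$ does not converge.
\end{thm}

Their proof uses radial elements, and it cannot go further: they also show that the expansion of a radial element does converge when $3/2<p<3$. Positive results for all $1<p<\infty$ were later obtained by Mei and Ricard \cite{MR} and by Mei, Ricard and Xu \cite{MRX}, for multipliers that depend on the first letters of a word. For hyperbolic groups, Ozawa \cite{Oza} proved that $\|P_n\|_{\infty\to\infty}=O(n)$, so $\|S_n\|_{p\to p}$ grows at most polynomially. To our knowledge the convergence of $S_nf$ for $3/2<p<3$, $p\ne2$, has remained open, already for the free group on two generators.

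We show that the answer is negative, with a polynomial rate.

\begin{thm}\label{thm=main}
Let $\Gamma$ be a non-elementary hyperbolic group, for instance a free group of finite rank at least $2$, with the word length of any finite generating set. There is $c>0$ such that for all $n\geq1$ and $1<p<\infty$,
\[
\|S_n\|_{p\to p}\ \ge\ c\,n^{\frac1{256}\left|\frac12-\frac1p\right|}.
\]
\end{thm}

For $s>0$ let $A_n^s=\binom{n+s}{n}$. The Ces\`aro means of order $s$ are the operators $C_n^s=\sum_{k\le n}(A^s_{n-k}/A_n^s)P_k$.

\begin{cor}\label{cor=divergence}
Let $\Gamma$ be as above and $1<p<\infty$, $p\neq2$. There is $f\in L_p(\widehat\Gamma)$ such that $\sup_n\|S_nf\|_p=\infty$. If $0<s<\frac1{256}|\frac12-\frac1p|$, there is also $f\in L_p(\widehat\Gamma)$ such that $\sup_n\|C^s_nf\|_p=\infty$.
\end{cor}

The second assertion has no counterpart in the Euclidean plane, where Bochner--Riesz means of every positive order converge for $4/3\le p\le4$ \cite{CS}.

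Theorem \ref{thm=main} is deduced from a construction in the free group $F_\infty$ of countably infinite rank. There we also control the projections onto spheres.

\begin{thm}\label{thm=infinite}
Let $\Gamma=F_\infty$ with its usual length. There is $c>0$ such that for all $n\ge1$ and $1<p<\infty$, both $\|S_n\|_{p\to p}$ and $\|P_n\|_{p\to p}$ are at least $c\,n^{\frac1{85}|\frac12-\frac1p|}$. Moreover, for $4/3\le p\le4$,
\[
\|P_n\|_{p\to p}\le(4n+4)^{\left|\frac12-\frac1p\right|}.
\]
\end{thm}

The numbers $85$ and $256$ come from crude choices of parameters. We do not know the exact growth exponent.

A related expansion appears in de la Salle's work \cite{dlS} on the strong Haagerup inequality of Kemp and Speicher \cite{KS}. There an even moment of a homogeneous polynomial of degree $d$ is expanded over non-crossing partitions. The Cauchy--Schwarz inequality bounds each term by the two terms obtained by reflecting its halves, and after repeated reflections only symmetric terms are left. These correspond to the $d+1$ places where a word can be cut, and the sum of their contributions accounts for the factor $\sqrt{d+1}$ in the strong Haagerup inequality.

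We use a similar accumulation over cuts to produce lower bounds. For a polynomial $f$ and $\theta\in\R$ put
\[
f_\theta=\sum_g e^{i\theta|g|}\hat f(g)\lambda(g).
\]
Let $u$ be a polynomial in one letter with $\|u\|_2=1$, and let $F=u(x_1)u(x_2)\cdots u(x_K)$ be a product of copies of $u$ in distinct generators. Each of the $K$ cuts of this product contributes
\[
\varphi(\theta)=\|u_\theta\|_4^4-1
\]
to $\|F_\theta\|_4^4$. When $K\varphi(\theta)$ is large, $F_\theta$ is essentially supported on a projection of trace $1/(K\varphi(\theta))$. Thus $\|F_\theta\|_p^p$ is of order $(K\varphi(\theta))^{p/2-1}$, even for $p$ close to $2$. The linear growth of free products behind this was also studied by Kargin \cite{Kar}.

On the other hand $S_n$ acts on the variable $\theta$ as a Riesz projection. If the $S_n$ were uniformly bounded, the Riesz projection would therefore satisfy a weighted inequality with the weight $\varphi^{p/2-1}$. For the holomorphic polynomials of \cite{KS,dlS}, $\|f_\theta\|_p$ does not depend on $\theta$, and there is no obstruction. The main new point is that, once inverses are allowed, $\varphi$ can be made as small as we like on one arc relative to another (Lemma \ref{lemma=letter}). No weighted inequality survives this. The passage from $S_n$ to a square function inequality is in the spirit of Meyer's lemma in \cite{Fef}, but no Besicovitch set is needed.

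Section \ref{sec=moments} contains the moment computations. In Section \ref{sec=inequalities} we construct $u$ and estimate averages of $|F_\theta|^2$ in $\theta$. The theorems are proved in Section \ref{sec=main}.

We use basic free probability as in \cite{NS}. For non-commutative $L_p$ spaces we need H\"older's inequality, duality, interpolation and the contractivity of conditional expectations \cite{PX}. The letters $c$ and $C$ denote positive constants that may change from line to line. They are absolute, except in Part \ref{part=hyperbolic}, where they may depend on $\Gamma$ and its generating set.

\section{Moments of free products}\label{sec=moments}

\subsection{Definitions and a Plancherel formula}

In this section and the next we work in $F_\infty$. A \emph{polynomial} is a finite sum $f=\sum\hat f(g)\lambda(g)$, and its \emph{degree} is the largest length in its support. It is \emph{normalized} if $\|f\|_2=1$, in which case $\|f_\theta\|_2=1$ for all $\theta$. Two polynomials $f,h$ are \emph{disjoint} if they involve disjoint sets of generators. They then belong to free subalgebras, and $(fh)_\theta=f_\theta h_\theta$ because no cancellation occurs in the product.

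Let $\mu$ be the uniform probability measure on $\R/2\pi\Z$.

\begin{dfn}
For a normalized polynomial $f$ and a continuous function $w\ge0$ on $\R/2\pi\Z$, put
\[
\rho_f(\theta)=(f_\theta)^*f_\theta,\qquad \rho_f[w]=\int w(\theta)\rho_f(\theta)\,d\mu(\theta),
\]
and
\[
\gamma_f(\theta,\theta')=\tau\big(\rho_f(\theta)\rho_f(\theta')\big)-1,\qquad
\varphi_f(\theta)=\gamma_f(\theta,\theta),
\]
\[
\beta_f(s)=\Big|\sum_g|\hat f(g)|^2e^{is|g|}\Big|^2.
\]
\end{dfn}

Note that $0\le\beta_f\le1$ and $\beta_f(\theta-\theta')=|\tau(f_\theta(f_{\theta'})^*)|^2$. The averages $\rho_f[w]$ are square functions of radial multipliers.

\begin{lemma}\label{lemma=plancherel}
Let $\chi(\theta)=\sum_km(k)e^{-ik\theta}$ be a trigonometric polynomial. For $j\in\Z$ put $f^{[j]}=\sum_gm(|g|-j)\hat f(g)\lambda(g)$. Then
\[
\sum_j(f^{[j]})^*f^{[j]}=\rho_f\big[|\chi|^2\big].
\]
\end{lemma}
\begin{proof}
We have $\sum_je^{ij\theta}f^{[j]}=\chi(\theta)f_\theta$. Multiply this on the left by its adjoint and integrate.
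\end{proof}

\subsection{Expansion over cuts}

The quantity $\gamma_f(\theta,\theta')$ is the scalar product of $\rho_f(\theta)-1$ and $\rho_f(\theta')-1$. By the Cauchy--Schwarz inequality it is controlled by its two reflections:
\begin{equation}\label{eq=reflection}
|\gamma_f(\theta,\theta')|\le\varphi_f(\theta)^{1/2}\varphi_f(\theta')^{1/2}.
\end{equation}
This resembles one step of the symmetrization of \cite{dlS}. For products the expansion over cuts is an identity.

\begin{lemma}\label{lemma=cuts}
Let $f_1,\dots,f_K$ be pairwise disjoint normalized polynomials. Then $F=f_1\cdots f_K$ is normalized and
\[
\gamma_F(\theta,\theta')=\sum_{l=1}^K\gamma_{f_l}(\theta,\theta')\prod_{k>l}\beta_{f_k}(\theta-\theta').
\]
\end{lemma}
\begin{proof}
By induction it is enough to treat a product $fh$ of two factors. It is normalized because distinct pairs of words have distinct products. Put $a=\rho_f(\theta)$, $a'=\rho_f(\theta')$ and $y=h_\theta(h_{\theta'})^*$. Since $\rho_{fh}(\theta)=(h_\theta)^*ah_\theta$,
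\[
\tau\big(\rho_{fh}(\theta)\rho_{fh}(\theta')\big)=\tau(aya'y^*).
\]
Now $\{a,a'\}$ is free from $\{y,y^*\}$ and $\tau(a)=\tau(a')=1$, so
\[
\tau(aya'y^*)=\tau(yy^*)+|\tau(y)|^2\big(\tau(aa')-1\big).
\]
Finally $\tau(yy^*)=1+\gamma_h(\theta,\theta')$ and $|\tau(y)|^2=\beta_h(\theta-\theta')$.
\end{proof}

To pass from $L_4$ to $L_p$ with $p$ close to $2$ we also need the sixth moment. It is governed by pairs of cuts.

\begin{lemma}\label{lemma=sixth}
Let $u$ be a normalized polynomial in one generator, and let $F=u(x_1)\cdots u(x_K)$ with distinct generators $x_k$. If $\|u_\theta\|_\infty\le4$, then
\[
\tau\big(\rho_F(\theta)^3\big)\le\big(1+9K\varphi_u(\theta)\big)^2.
\]
\end{lemma}
\begin{proof}
Let $\kappa_n$ denote the free cumulants. For an element $a$ of trace $1$ we have $\kappa_2(a)=\tau((a-1)^2)$, $\kappa_3(a)=\tau((a-1)^3)$ and $\tau(a^3)=1+3\kappa_2(a)+\kappa_3(a)$.

If $a,b$ are free, then $\kappa_n(ab)=\sum_{\pi\in NC(n)}\kappa_\pi(a)\kappa_{\pi^c}(b)$, where $\pi^c$ is the Kreweras complement \cite[Theorem 14.4]{NS}. When $\tau(a)=\tau(b)=1$ this gives
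\[
\kappa_2(ab)=\kappa_2(a)+\kappa_2(b),\qquad
\kappa_3(ab)=\kappa_3(a)+\kappa_3(b)+3\kappa_2(a)\kappa_2(b).
\]
Apply this $K-1$ times, using that $y^*ay$ and $ayy^*$ have the same moments. With $\varphi=\varphi_u(\theta)$ we get
\[
\tau\big(\rho_F(\theta)^3\big)=1+3K\varphi+K\kappa_3(|u_\theta|^2)+3\binom K2\varphi^2.
\]
Since $\||u_\theta|^2-1\|_\infty\le15$, we have $|\kappa_3(|u_\theta|^2)|\le15\varphi$, and the lemma follows.
\end{proof}

\section{Inequalities}\label{sec=inequalities}

From now on $\Lambda$ is an integer larger than a suitable absolute constant, and
\[
\eps=\Lambda^{-8},\qquad D=\Lambda^{22},\qquad V=\Lambda^{53},\qquad K=\Lambda^{62},\qquad I=[-\pi/32,\pi/32].
\]
These choices give
\begin{equation}\label{eq=parameters}
K\eps=\Lambda V,\qquad KD^2=V^2.
\end{equation}

\subsection{A polynomial in one letter}

We identify a polynomial in one generator with a trigonometric polynomial in $z\in\T$. The map $u\mapsto u_\theta$ then rotates the positive frequencies in one direction and the negative frequencies in the other.

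We take $u$ close to $B_1(z)+B_2(\bar z)-1$, where $B_1,B_2$ are inner functions that are very close to $1$ outside an arc. When $\theta$ varies the two arcs move in opposite directions, and $u_\theta$ is nearly unimodular unless they overlap.

\begin{lemma}\label{lemma=letter}
There are a normalized polynomial $u$ in one generator, of degree at most $D$, and a trigonometric polynomial $\chi$ of degree at most $2\Lambda$, with $0\le\chi\le1$ and $\int\chi\,d\mu=1/4$, such that:
\begin{enumerate}
\item[(i)] $\|u_\theta\|_\infty\le4$ and $\varphi_u(\theta)\le C\eps$ for all $\theta$;
\item[(ii)] $\varphi_u(\theta)\ge\eps/10$ for $\theta\in I$;
\item[(iii)] $\chi(\theta)\varphi_u(\theta)\le C\eps/\Lambda$ for all $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta$ be the convolution of the indicator function of $[-\pi/4,\pi/4]$ with the Fej\'er kernel $\Lambda^{-1}\sin^2(\Lambda t/2)/\sin^2(t/2)$. It is a trigonometric polynomial of degree less than $\Lambda$, with $0\le\eta\le1$ and mean $1/4$. It satisfies
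\begin{equation}\label{eq=eta}
\eta(t)\ge\tfrac12\quad\text{if }|t|\le\tfrac\pi8,\qquad
\eta(t)\le C/\Lambda\quad\text{if }\tfrac\pi3\le|t|\le\pi.
\end{equation}
Put $\omega=\eta+1/\Lambda$ and $\chi(\theta)=\eta(2\theta-\pi)$. We will construct $u$ with $\|u_\theta\|_\infty\le4$ and
\begin{equation}\label{eq=profile}
\varphi_u(\theta)=8\eps\int\omega(\theta+\alpha)\,\omega(\theta-\alpha)\,d\mu(\alpha)+O(\eps\Lambda^{-4})
\end{equation}
uniformly in $\theta$.

This implies the lemma. Point (i) is clear. If $\theta\in I$, then $|\theta\pm\alpha|\le\pi/8$ for $|\alpha|\le\pi/16$, so the integral is at least $1/64$ and (ii) holds. For (iii), observe that $(\theta+\alpha)+(\theta-\alpha)-(2\theta-\pi)=\pi$. One of these three numbers is therefore at distance at least $\pi/3$ from $2\pi\Z$, and \eqref{eq=eta} gives $\chi(\theta)\omega(\theta+\alpha)\omega(\theta-\alpha)\le C/\Lambda$.

\smallskip
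\emph{Construction of $u$.} Let $\Omega(z)=\hat\omega(0)+2\sum_{k\ge1}\hat\omega(k)z^k$. Then $\Re\Omega(e^{it})=\omega(t)$ and $|\Omega|\le2\Lambda$ on $\T$. Put $\delta=\Lambda^{-4}$, so that $\delta^2=\eps$, and $Q=1-\delta\Omega$. On $\T$,
\[
|Q|^2\le1-2\delta/\Lambda+4\delta^2\Lambda^2\le1-\Lambda^{-5}.
\]
For $|w|<1$ and $\zeta\in\T$, consider the unimodular number
\[
B(w,\zeta)=\frac{w+\zeta}{1+\bar w\zeta}=w+(1-|w|^2)\sum_{k\ge1}(-\bar w)^{k-1}\zeta^k.
\]
Substituting a polynomial for $w$ and a high power of $z$ for $\zeta$ is a classical way of producing inner functions. As we want a polynomial, we first truncate the series. For $z,\zeta\in\T$ let
\[
A(z,\zeta)=Q(z)+(1-|Q(z)|^2)\sum_{k=1}^{\Lambda^6}\big(-\overline{Q(z)}\big)^{k-1}\zeta^k.
\]
Then
\begin{equation}\label{eq=truncation}
|A(z,\zeta)-B(Q(z),\zeta)|\le2|Q(z)|^{\Lambda^6}\le2e^{-\Lambda/2}.
\end{equation}
The coefficient of $\zeta^k$ in $A$ has its frequencies in $[-k\Lambda,\Lambda]$. Hence $A(z,z^N)$ has only non-negative frequencies when $N\ge\Lambda$. Take $N_1=\Lambda^8$ and $N_2=\Lambda^{15}$, and define
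\[
u^0(z)=A(z,z^{N_1})+A(\bar z,\bar z^{N_2})-1,\qquad u=u^0/\|u^0\|_2.
\]
The degree of $u^0$ is at most $\Lambda^{21}+\Lambda\le D$. Because of the signs of the frequencies in its two halves,
\[
u^0_\theta(z)=U_\theta\big(z,e^{iN_1\theta}z^{N_1},e^{iN_2\theta}z^{-N_2}\big),
\]
where
\[
U_\theta(z,\zeta,\zeta')=A(e^{i\theta}z,\zeta)+A(e^{i\theta}\bar z,\zeta')-1.
\]

\smallskip
\emph{Computation of $\varphi_u$.} The functions $|U_\theta|^2$ and $|U_\theta|^4$ are combinations of monomials $z^j\zeta^k\zeta'^{\,l}$ with $|j|\le4\Lambda^7$ and $|k|,|l|\le4\Lambda^6$. In this range $j+kN_1-lN_2=0$ only if $j=k=l=0$. So the mean and variance of $|u^0_\theta|^2$ on $\T$ are those of $|U_\theta|^2$ on $\T^3$.

Write $z=e^{i\alpha}$, $w=Q(e^{i(\theta+\alpha)})$ and $w'=Q(e^{i(\theta-\alpha)})$, and put
\[
a=B(w,\zeta)-1,\qquad b=B(w',\zeta')-1.
\]
By \eqref{eq=truncation}, $U_\theta=1+a+b+O(e^{-\Lambda/2})$. Since $|1+a|=|1+b|=1$,
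\[
|1+a+b|^2=1+2\Re(a\bar b).
\]
Let $\E$ denote the average over $\zeta$ and $\zeta'$. The function $a$ is analytic in $\zeta$, so $\E a=w-1$ and $\E a^2=(w-1)^2$. Also
\[
\E|a|^2=-2\Re\E a=2\delta\,\omega(\theta+\alpha).
\]
The same formulas hold for $b$, with $w'$ and $\theta-\alpha$. Since $a$ and $b$ are independent and $|w-1|,|w'-1|\le2\Lambda^{-3}$, we obtain $\E\,2\Re(a\bar b)=O(\Lambda^{-6})$ and
\[
\E\big(2\Re(a\bar b)\big)^2=2\E|a|^2\,\E|b|^2+2\Re\big(\E a^2\,\overline{\E b^2}\big)
=8\eps\,\omega(\theta+\alpha)\omega(\theta-\alpha)+O(\Lambda^{-12}).
\]
Now integrate over $\alpha$. We find that $\|u^0\|_2^2=1+O(\Lambda^{-6})$ and that the variance of $|u^0_\theta|^2$ is given by the right-hand side of \eqref{eq=profile}. As $\varphi_u(\theta)$ is this variance divided by $\|u^0\|_2^4$, \eqref{eq=profile} follows. Finally $|u^0_\theta|\le3+4e^{-\Lambda/2}$, so $\|u_\theta\|_\infty\le4$.
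\end{proof}

\subsection{Averages}

Let $x_1,\dots,x_K,y_1,\dots,y_V$ be distinct generators. With $u$ as in Lemma \ref{lemma=letter}, put
\[
F=u(x_1)\cdots u(x_K),\qquad v=\frac1{\sqrt V}\sum_{j=1}^V\lambda(y_j^{\,j}),\qquad H=Fv.
\]
The polynomial $H$ is normalized and has degree at most $KD+V\le2\Lambda^{84}$. The role of the factor $v$ is to make $\rho_H(\theta)$ and $\rho_H(\theta')$ decorrelate at the known scale $|\theta-\theta'|\approx1/V$.

\begin{prop}\label{prop=averages}
We have $\|\rho_H[\chi^2]\|_2\le C$, whereas
\[
\|\rho_H[1]\|_q\ge c\,\Lambda^{1-1/q}\qquad\text{for }1\le q\le2.
\]
\end{prop}
\begin{proof}
The elements $y_j^{\,j}$ form a free family. Haagerup's inequality \cite[Lemma 1.4]{Haa} for words of length one therefore gives $\|v_\theta\|_\infty\le2$, whence $0\le1+\gamma_v\le4$. Moreover
\[
\beta_v(s)=\Big|\frac1V\sum_{j=1}^Ve^{ijs}\Big|^2.
\]
So $\int\beta_v\,d\mu=1/V$, and $\beta_v(s)\ge\cos^2(1/2)\ge3/4$ for $|s|\le1/V$. By Lemma \ref{lemma=cuts}, with $s=\theta-\theta'$,
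\begin{equation}\label{eq=twotimes}
\tau\big(\rho_H(\theta)\rho_H(\theta')\big)=1+\gamma_v(\theta,\theta')+\beta_v(s)\,\gamma_u(\theta,\theta')\sum_{l=0}^{K-1}\beta_u(s)^l.
\end{equation}

\smallskip
\emph{The upper bound.} Put $\psi=\chi^2\varphi_u^{1/2}$. By \eqref{eq=twotimes}, \eqref{eq=reflection} and Young's inequality,
\[
\|\rho_H[\chi^2]\|_2^2\le4+K\iint\beta_v(\theta-\theta')\psi(\theta)\psi(\theta')\,d\mu(\theta)\,d\mu(\theta')
\le4+\frac KV\int\chi^4\varphi_u\,d\mu.
\]
The last term is at most $C$, by Lemma \ref{lemma=letter}(iii) and \eqref{eq=parameters}.

\smallskip
\emph{The lower bound.} Let $J\subset I$ be an interval of length $1/V$, and let
\[
\sigma_J=\frac1{\mu(J)}\int_J\rho_H(\theta)\,d\mu(\theta).
\]
We estimate the second and third moments of $\sigma_J$. Take $\theta,\theta'\in J$ and $s=\theta-\theta'$. Since $u$ has degree at most $D$,
\[
\beta_u(s)=\sum_{k,l}|\hat u(k)|^2|\hat u(l)|^2\cos\big((|k|-|l|)s\big)\ge1-\frac{D^2}{2V^2}.
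\]
By \eqref{eq=parameters} it follows that $\beta_u(s)^l\ge1/2$ for $l\le K$. Next, $\|u_\theta-u_{\theta'}\|_2\le D/V$, so $\||u_\theta|^2-|u_{\theta'}|^2\|_2\le8D/V$. Using Lemma \ref{lemma=letter}(ii) and $D/V=\Lambda^{-31}$, we get
\[
\gamma_u(\theta,\theta')\ge\varphi_u(\theta)-\frac{8D}V\,\varphi_u(\theta)^{1/2}\ge\frac\eps{20}.
\]
Thus \eqref{eq=twotimes} gives
\[
\tau(\sigma_J^2)\ge cK\eps.
\]
On the other hand, $\|\rho_H(\theta)\|_3\le\|v_\theta\|_\infty^2\|\rho_F(\theta)\|_3$. The triangle inequality, Lemma \ref{lemma=sixth} and Lemma \ref{lemma=letter}(i) therefore give
\[
\tau(\sigma_J^3)\le C(K\eps)^2.
\]
By H\"older's inequality, for $1\le q\le2$,
\begin{equation}\label{eq=slice}
\tau(\sigma_J^q)\ge\frac{\tau(\sigma_J^2)^{3-q}}{\tau(\sigma_J^3)^{2-q}}\ge c\,(K\eps)^{q-1}.
\end{equation}

It remains to add up the intervals. The function $t\mapsto t^{q-1}$ is operator monotone, so for positive $a,b$,
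\[
\tau\big((a+b)^q\big)=\tau\big(a(a+b)^{q-1}\big)+\tau\big(b(a+b)^{q-1}\big)\ge\tau(a^q)+\tau(b^q).
\]
The interval $I$ contains at least $V/6$ disjoint intervals $J$ of length $1/V$, and $\rho_H[1]\ge\sum_J\mu(J)\sigma_J$. By \eqref{eq=slice} and \eqref{eq=parameters},
\[
\tau\big(\rho_H[1]^q\big)\ge c\,V\cdot V^{-q}(K\eps)^{q-1}=c\,\Lambda^{q-1}.\qedhere
\]
\end{proof}

\section{Main result}\label{sec=main}

\subsection{The free group of infinite rank}

We now turn the two averages of Proposition \ref{prop=averages} into a single polynomial and its truncation.

\begin{prop}\label{prop=example}
Let $n\ge\Lambda^{85}$. There is a polynomial $G$ in at most $n$ generators, of degree at most $2n$, such that for all $2\le p\le4$,
\[
\|G\|_p\le C,\qquad\|S_nG\|_p\ge c\,\Lambda^{\frac12-\frac1p},\qquad\|P_nG\|_p\ge c\,\Lambda^{\frac12-\frac1p}.
\]
\end{prop}
\begin{proof}
Write $\chi(\theta)=\sum_km(k)e^{-ik\theta}$, and define $H^{[j]}$ from $H$ and $m$ as in Lemma \ref{lemma=plancherel}. It vanishes unless $-2\Lambda\le j\le2\Lambda^{84}+2\Lambda$. For each $j$ in this range choose a new generator $t_j$. Note that $n-j\geq1$, and put
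\[
G=\sum_j\lambda(t_j^{\,n-j})\,H^{[j]}.
\]
The total number of generators used is at most $\Lambda^{85}\le n$. A word $g$ in the support of $H^{[j]}$ gives a word of length $n+(|g|-j)$ in $G$. In particular $G$ has degree at most $n+2\Lambda\le2n$. It also follows that $S_nG$ and $P_nG$ are given by the same formula as $G$, with $m$ replaced by $m1_{k\le0}$ and by $m1_{k=0}$ respectively.

Let $F'$ be the subgroup generated by the letters of $H$. By Lemma \ref{lemma=plancherel},
\begin{equation}\label{eq=square}
G^*G=\rho_H[\chi^2]+\sum_{i\ne j}(H^{[i]})^*\,\lambda(t_i^{\,i-n}t_j^{\,n-j})\,H^{[j]}.
\end{equation}
The words $g\,t_i^{\,i-n}t_j^{\,n-j}g'$, with $g,g'\in F'$ and $i\ne j$, are pairwise distinct and do not belong to $F'$. Hence
\[
\|G\|_4^4=\|\rho_H[\chi^2]\|_2^2+\sum_{i\neq j}\|H^{[i]}\|_2^2\,\|H^{[j]}\|_2^2\le\|\rho_H[\chi^2]\|_2^2+1,
\]
where we used $\sum_j\|H^{[j]}\|_2^2=\int\chi^2d\mu\le1$. By Proposition \ref{prop=averages}, $\|G\|_p\le\|G\|_4\le C$.

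Now let $\chi_-(\theta)=\sum_{k\le0}m(k)e^{-ik\theta}$. Since $\chi$ is real and non-negative,
\[
2\Re\chi_-=\chi+m(0)\ge\tfrac14,
\]
so $|\chi_-|\ge1/8$ everywhere. Formula \eqref{eq=square} also applies to $S_nG$. It shows that the conditional expectation of $(S_nG)^*(S_nG)$ onto the von Neumann algebra of $F'$ is $\rho_H[|\chi_-|^2]$, which is at least $\rho_H[1]/64$. With $q=p/2$, Proposition \ref{prop=averages} gives
\[
\|S_nG\|_p^2=\|(S_nG)^*(S_nG)\|_q\ge\tfrac1{64}\|\rho_H[1]\|_q\ge c\,\Lambda^{1-2/p}.
\]
For $P_nG$ the argument is the same, with the constant function $m(0)=1/4$ in place of $\chi_-$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm=infinite}]
Let $T$ be $S_n$ or $P_n$. It is a non-zero projection, so its norm is at least $1$ and we may assume that $n$ is large. For $2\le p\le4$, apply Proposition \ref{prop=example} with $\Lambda=\lfloor n^{1/85}\rfloor$.

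For $p>4$, interpolation between $L_2$ and $L_p$ gives
\[
\|T\|_{p\to p}\ge\|T\|_{4\to4}^{\,4(1/2-1/p)},
\]
because $\|T\|_{2\to2}=1$. The exponent on the right lies in $[1,2]$, so the estimate for $p=4$ implies the one for $p$, with a constant independent of $p$. The case $p<2$ follows by duality, since $T$ is self-adjoint.
\end{proof}

\subsection{Hyperbolic groups}\label{part=hyperbolic}

We transfer the example by an embedding that multiplies lengths by a large factor, up to an error that does not affect the truncation. The next lemma is standard. For a free group with its usual length it is obvious: take for $a,b$ two elements of the basis, and $\ell=1$.

\begin{lemma}\label{lemma=pingpong}
Let $\Gamma$ be a non-elementary hyperbolic group. There are $a,b\in\Gamma$ freely generating a free subgroup, and $\ell>0$, with the following property. If the reduced word of $g\in\langle a,b\rangle$ has $r$ letters $a^{\pm1}$ and $r'$ letters $b^{\pm1}$, then
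\[
\big||g|-\ell r\big|\le C(r'+1).
\]
\end{lemma}
\begin{proof}
We use basic facts on hyperbolic groups from \cite{GH}. Let $(x|y)_z$ be the Gromov product and $\delta_0$ the constant in the four-point inequality. Choose $a,b$ of infinite order with disjoint pairs of fixed points on the boundary. There is $C_0$ such that $(a^k|b^l)_e\le C_0$ for all $k,l\in\Z$, and $(a^{-k}|a^l)_e\le C_0$ for all $k,l\geq0$. Replacing $a$ and $b$ by powers, we may assume that $|a^k|$ and $|b^k|$ exceed $2C_0+2\delta_0$ for $k\ne0$.

For $k,l\ge0$ we have $|a^k|+|a^l|-2C_0\le|a^{k+l}|\le|a^k|+|a^l|$. Hence $|a^k|=\ell|k|+O(1)$ for some $\ell>0$.

Write $g=h_1\cdots h_s$, where the $h_i$ are alternately non-trivial powers of $a$ and of $b$, and put $g_i=h_1\cdots h_i$. We claim that $(e|g_{i+1})_{g_i}\le C_0+\delta_0$ for $0\le i<s$. This is clear for $i=0$. If it holds for $i-1$, then
\[
(e|g_{i-1})_{g_i}=|h_i|-(e|g_i)_{g_{i-1}}>C_0+\delta_0.
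\]
Since $(g_{i-1}|g_{i+1})_{g_i}\le C_0$, the four-point inequality gives the claim for $i$.

It follows that $|g_{i+1}|\ge|g_i|+|h_{i+1}|-2(C_0+\delta_0)>|g_i|$. So $a,b$ are free, and $|g|=\sum|h_i|+O(s)$. As $s\le2r'+1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=main}]
Denote the radius in $\Gamma$ by $R$. As in the previous proof, we may assume that $R$ is large and $2\le p\le4$. Put
\[
\Lambda=\lfloor R^{1/256}\rfloor,\qquad n=\Lambda^{85},\qquad L=\Big\lfloor\frac R{\ell(n+1/2)}\Big\rfloor.
\]
Since $R\ge\Lambda n^3$, we have $L\ge c\Lambda n^2$.

Let $G$ be given by Proposition \ref{prop=example}. We regard it as a polynomial on a free group $F_n$ with basis $z_1,\dots,z_n$. The homomorphism $\iota:F_n\to\Gamma$ defined by $\iota(z_i)=b^ia^Lb^{-i}$ is injective, so it preserves the $L_p$ norms of polynomials.

If $w\in F_n$ and $|w|\le2n$, the reduced word of $\iota(w)$ has exactly $L|w|$ letters $a^{\pm1}$ and at most $3n^2$ letters $b^{\pm1}$. By Lemma \ref{lemma=pingpong},
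\[
|\iota(w)|=\ell L|w|+O(n^2).
\]
On the other hand $R=\ell L(n+1/2)+O(n)$. For large $R$ both errors are smaller than $\ell L/4$. Therefore $|\iota(w)|\le R$ if and only if $|w|\le n$, that is, $S_R\,\iota(G)=\iota(S_nG)$. We conclude that
\[
\|S_R\|_{p\to p}\ge\frac{\|S_nG\|_p}{\|G\|_p}\ge c\,\Lambda^{\frac12-\frac1p}\ge c\,R^{\frac1{256}(\frac12-\frac1p)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor=divergence}]
The first assertion follows from Theorem \ref{thm=main} and the uniform boundedness principle. For the second, use the identity of formal power series
\[
\sum_nS_nz^n=(1-z)^s\sum_nA_n^s\,C_n^s\,z^n.
\]
The Taylor coefficients of $(1-z)^s$ are absolutely summable and $A_n^s=O(n^s)$. If the operators $C_n^s$ were uniformly bounded on $L_p(\widehat\Gamma)$, we would get $\|S_n\|_{p\to p}=O(n^s)$, contradicting Theorem \ref{thm=main}. We apply the uniform boundedness principle again.
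\end{proof}

\subsection{Upper bounds}

It remains to prove the last assertion of Theorem \ref{thm=infinite}. This is the fourth moment case of the estimate by cuts, with the block matrices used in \cite{Buc,dlS}. We include it for comparison with the lower bound.

Let $f$ be a polynomial on $F_\infty$ and $h=P_nf$. For $0\le l\le n$ let $M_l$ be the matrix whose rows are indexed by the words $r$ of length $l$ and whose columns are indexed by the words $s$ of length $n-l$. Its entry is $\hat f(rs)$ if the product $rs$ is reduced, and $0$ otherwise.

Expand $h^*h$ and group the pairs of words according to the length $l$ of their longest common prefix. Every word in the support of $h^*h$ is uniquely of the form $s^{-1}s'$, where $s,s'$ have length $n-l$ and are either empty or begin with different letters. Its coefficient is the entry $(s,s')$ of $M_l^*M_l$. In terms of Schatten norms, this gives
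\[
\|h\|_4^4\le\sum_{l=0}^n\|M_l\|_4^4.
\]

The matrix $(\hat f(rs))_{r,s}$ is a submatrix of the operator $f$, and $M_l$ is obtained from it by removing a block-diagonal part. Hence $\|M_l\|_\infty\le2\|f\|_\infty$, and this holds for every $f$ in the von Neumann algebra. Also $\|M_l\|_2\le\|f\|_2$. By interpolation $\|M_l\|_4\le\sqrt2\,\|f\|_4$, so that
\[
\|P_n\|_{4\to4}\le(4n+4)^{1/4}.
\]
Interpolation with $L_2$ and duality give the bound for $4/3\le p\le4$. This completes the proof of Theorem \ref{thm=infinite}.

\end{document}
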